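\documentclass[12pt,reqno]{amsproc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{lmodern}

\DeclareMathOperator{\diam}{diam}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\HP}{\mathcal H(P)}

\newtheorem{ut}{Theorem}
\numberwithin{ut}{section}
\numberwithin{equation}{section}
\newtheorem{up}[ut]{Proposition}
\newtheorem{uc}[ut]{Corollary}
\newtheorem{ucl}[ut]{Claim}
\theoremstyle{definition}
\newtheorem{ue}[ut]{Example}

\begin{document}

\title{The homeomorphism group of the pseudo-arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homeomorphism group of the pseudo-arc is connected and one-dimensional. Like Erd\H{o}s space, it has the same dimension as its countable power.
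\end{abstract}

\maketitle

\section{Introduction}

\textit{Erd\H{o}s space}, the additive group
$$\mathfrak E:=\ell^2\cap \mathbb Q^\omega$$
with the norm topology, is totally disconnected and $1$-dimensional, and so are its countable powers \cite{dims,erd}. Spaces of this kind arise naturally in two settings. One is complex dynamics: Kawamura, Oversteegen and Tymchatyn \cite{kot} found the complete version of $\mathfrak E$ among the endpoints of exponential Julia sets, and Lipham \cite{lip} found $\mathfrak E$ itself there. The other is the study of homeomorphism groups. Brechner \cite{bre} showed that the homeomorphism groups of the Sierpi\'nski carpet and the Menger curve are totally disconnected but not zero-dimensional. Oversteegen and Tymchatyn \cite{ot} proved that they are $1$-dimensional by isolating a property which they share with $\mathfrak E$, and Dijkstra and van Mill \cite{erd} went on to identify many groups of homeomorphisms with $\mathfrak E$. This paper treats a classical curve which those methods did not reach.

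A \textit{continuum} is a non-empty compact connected metric space. It is \textit{hereditarily indecomposable} if any two of its subcontinua which meet are nested, and \textit{chainable} if it admits maps to $[0,1]$ with arbitrarily small fibers. The \textit{pseudo-arc} $P$ is the only non-degenerate continuum with both properties \cite{bing}. Let $\HP$ be its group of homeomorphisms, with the topology of uniform convergence.

Lewis \cite{lew83} proved that $\HP$ contains no non-degenerate continuum. To our knowledge, it has remained open whether $\HP$ is totally disconnected, and whether its dimension is zero, positive and finite, or infinite. These questions go back to Brechner; see \cite{lewp,lews}. We answer both.

\begin{ut}\label{main}
The group $\HP$ is connected and $1$-dimensional.
\end{ut}

\noindent Thus $\HP$ has the same dimension as the groups of the carpet and the Menger curve, but unlike them it does not embed in $\mathfrak E$. In Section 5 we will see that it nevertheless shares the property for which $\mathfrak E$ is known: taking powers does not increase its dimension.

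\subsection*{Sketch of proof}
The continuous decompositions of $P$ into subcontinua, which we call levels, can be deformed into one another. Moreover, a homeomorphism between two levels lifts to any pair of finer levels. Given a clopen partition of $\HP$, we use these facts to find levels $\A<\B$, as close together as we wish, such that the partition is already detected by the way homeomorphisms permute the members of $\A$ within the members of $\B$. Such permutations lift to homeomorphisms of $P$ which are close to each other. Repeating this produces a point on the boundary of a clopen set, which is the contradiction that Erd\H{o}s reached in \cite{dims}. The main difficulty is to make the inverses converge as well.

The bound $\dim\HP\leq 1$ will come from a criterion of Levin and Pol \cite{lp}. Sections 2 and 3 contain the material on levels and lifts, and Theorem \ref{main} is proved in Section 4.

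\section{Continua and levels}

\subsection{Classical facts}
All maps are continuous. For a continuum $X$ we let $C(X)$ be the space of its subcontinua. The letter $d$ denotes both a metric and the associated Hausdorff metric. A \textit{Whitney map} is a map $\mu:C(X)\to[0,\infty)$ which vanishes on singletons and is strictly increasing with respect to inclusion. Every continuum has one. A \textit{$\delta$-map} is a map whose fibers have diameter less than $\delta$. See \cite{nad} for general background.

We will use the following properties of a pseudo-arc $X$.
\begin{enumerate}
\item[(P1)] The subcontinua containing a given point form an arc in $C(X)$, ordered by inclusion \cite{kel}.
\item[(P2)] Every non-degenerate subcontinuum of $X$ is a pseudo-arc. So is every non-degenerate image of $X$ under a map with connected fibers \cite{moi,bing}.
\item[(P3)] Given $f:X\to\mathbb R$ and $\delta,\theta>0$, there are a $\delta$-map $g:X\to\mathbb R$ and a uniformly continuous $\alpha:\mathbb R\to\mathbb R$ with $|\alpha g-f|<\theta$.
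\item[(P4)] If $X'$ is a pseudo-arc, $f:X\to[0,1]$ and $f':X'\to[0,1]$ are onto, and $\varepsilon>0$, then there is a homeomorphism $u:X'\to X$ with $|fu-f'|<\varepsilon$ \cite[Theorem 4.4]{is}.
\end{enumerate}
Property (P3) is just chainability. Take $g$ so that $f$ varies by less than $\theta$ on each fiber of $g$, and define $\alpha$ by a partition of unity.

We will also use this observation. If $\varphi,\psi$ are real-valued maps on a continuum $Y$, then
\begin{equation}\label{coin}
\varphi(Y)\subset\psi(Y)\quad\Longrightarrow\quad \varphi(y)=\psi(y)\text{ for some }y\in Y.
\end{equation}
Indeed $\psi-\varphi\geq 0$ where $\psi$ is largest, and $\psi-\varphi\leq 0$ where $\psi$ is smallest.

\subsection{Levels}
A \textit{level} of a pseudo-arc $X$ is a closed set $\A\subset C(X)$ whose members partition $X$. Write $\A(x)$ for the member containing $x$. The function $x\mapsto\A(x)$ has a closed graph, so it is continuous. By (P2), the space $\A$ is a pseudo-arc or a single point. Since continua which meet are nested,
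\begin{equation}\label{sat}
\parbox{0.8\textwidth}{a continuum which contains a member of $\A$, or which meets two members of $\A$, is a union of members of $\A$.}
\end{equation}

\begin{ue}
The singletons form a level $\mathbf 0$, which we identify with $X$. Another level is $\mathbf 1=\{X\}$. By (P1), every non-empty fiber of a Whitney map is a level; this is due to Kelley \cite{kel}.
\end{ue}

The set of levels has the metric $d(\A,\B)=\max_x d(\A(x),\B(x))$. We write $\A<\B$ if $\A(x)\subsetneq\B(x)$ for every $x$, and $\A\leq\B$ if $\A<\B$ or $\A=\B$. The relation $<$ is open, because it says that $\mu(\A(x))<\mu(\B(x))$ for all $x$. Put
$$(\A,\B)=\{\M:\A<\M<\B\}.$$
If $\A<\B$, then the sets $\{A\in\A:A\subset B\}$, for $B\in\B$, form a level of the pseudo-arc $\A$. Its members are non-degenerate, and we identify it with $\B$.

\begin{up}\label{path}
If $\A<\B$, then there is a continuous path of levels $(\cC_t)_{t\in[0,1]}$ from $\A$ to $\B$ such that $\cC_s<\cC_t$ whenever $s<t$. The set $(\A,\B)$ is connected.
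\end{up}

\begin{proof}
Let $Z$ be the compact set of all $M\in C(X)$ such that $\A(x)\subset M\subset\B(x)$ for some $x$. By \eqref{sat}, these inclusions then hold for every $x\in M$. Let $\mu$ and $\nu$ be Whitney maps for $X$ and $\A$, respectively. For $M\in Z$ and $x\in M$ put
$$a(M)=\nu(\{A\in\A:A\subset M\})\quad\text{and}\quad b(M)=\mu(\B(x))-\mu(M).$$
The map $a$ is strictly increasing and vanishes exactly on $\A$. The map $b$ is strictly decreasing and vanishes exactly on $\B$. So $w=a/(a+b)$ is continuous and strictly increasing. By (P1), each point of $X$ lies in exactly one member of $\cC_t:=w^{-1}(t)$. The function $(x,t)\mapsto\cC_t(x)$ has a closed graph, so this is the required path.

If $\M,\N\in(\A,\B)$, then $\M<\cC_t$ and $\N<\cC_t$ for some $t<1$. Increasing paths join both $\M$ and $\N$ to $\cC_t$ within $(\A,\B)$.
\end{proof}

\subsection{A criterion for dimension at most one}
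Levin and Pol used the next result to give a short proof of the theorem of Oversteegen and Tymchatyn.

\begin{up}[\cite{lp}]\label{levpol}
Let $S$ be a subset of a compact metric space $K$. Suppose that for each $\varepsilon>0$ there is an open set $U\subset K$ containing $S$ such that every continuum in $U$ has diameter at most $\varepsilon$. Then $\dim S\leq 1$.
\end{up}

\section{Lifting homeomorphisms}

Let $\A\leq\B$ and $\A'\leq\B'$ be levels of pseudo-arcs $X$ and $X'$. A homeomorphism $j:\A\to\A'$ is a \textit{lift} of a homeomorphism $k:\B\to\B'$ if $j(A)\subset k(B)$ whenever $A\subset B$. A lift of a lift is a lift. A homeomorphism $h:X\to X'$ lifts $k$ exactly when $h(B)=k(B)$ for all $B\in\B$.

Lifting theorems for continuous decompositions into pseudo-arcs are due to Bing and Jones \cite{bj} and to Lewis \cite{lew84,lew85}. We need a version with an estimate, so we give a complete proof.

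\subsection{Maps with prescribed ranges}
Let $\B>\mathbf 0$ be a level of $X$. Let $\Theta$ assign to each $B\in\B$, continuously, a non-degenerate compact interval $\Theta(B)$. Let $V\subset X\times\mathbb R$ be open. A \textit{solution} over a compact set $K\subset\B$ is a map $\gamma:\bigcup K\to\mathbb R$ whose graph lies in $V$, and such that $\gamma(B)=\Theta(B)$ for all $B\in K$.

\begin{up}\label{glue}
If there is a solution over $\{B\}$ for every $B\in\B$, then there is a solution over $\B$.
\end{up}

\begin{proof}
A map $\gamma$ which is non-constant on each $B$ in its domain can be \textit{normalized}, by composing it on each $B$ with the increasing affine map of $\gamma(B)$ onto $\Theta(B)$. The result is continuous, and on $B$ it differs from $\gamma$ by at most $d(\gamma(B),\Theta(B))$. By Tietze's theorem and normalization, a solution over $K$ extends to a solution over a closed neighborhood of $K$. Since $\B$ is compact, it is enough to show that if there are solutions over $K_1$ and $K_2$, then there is one over $K=K_1\cup K_2$.

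For $i=1,2$ take an open set $O_i\supset K_i$ in $\B$, and a map $\gamma_i:X\to\mathbb R$ which is a solution over $\overline{O_i}$. Choose $\eta>0$ so that every $\Theta(B)$ is longer than $2\eta$, and
$$\{x\}\times[\gamma_i(x)-2\eta,\gamma_i(x)+2\eta]\subset V\quad\text{for all }x\in\textstyle\bigcup\overline{O_i},\ i=1,2.$$
By Proposition \ref{path} there is a level $\A<\B$ so close to $\B$ that both maps $\gamma_i$ vary by less than $\eta/2$ over distances up to $d(\A,\B)$. Put
$$W=\{x\in X:|\gamma_1(x)-\gamma_2(x)|<\eta\}.$$
By \eqref{coin}, the two maps agree somewhere on each $B\in K_1\cap K_2$. Hence $W$ meets every member of $\A$ which lies in such a $B$.

Since $\A$ is chainable, there is a map $\psi:\A\to\mathbb R$ whose range on each set $\{A\in\A:A\subset B\}$, $B\in\B$, has length at least $2$. Let $E_1=\bigcup\psi^{-1}(2\mathbb Z)$ and $E_2=\bigcup\psi^{-1}(2\mathbb Z+1)$. These closed sets are disjoint, and each of them meets every member of $\B$. Define
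\begin{align*}
Z_1&=\textstyle\bigcup(K\setminus O_2)\cup\big(E_1\cap\bigcup K_1\big);\text{ and}\\
Z_2&=\textstyle\bigcup(K\setminus O_1)\cup\big(E_2\cap\bigcup K_2\big).
\end{align*}
The sets $Z_i\subset\bigcup K_i$ are closed and disjoint, and are unions of members of $\A$.

Let $Y=\bigcup K$, and suppose a continuum $M\subset Y$ meets both $Z_1$ and $Z_2$. By \eqref{sat}, $M$ is a union of members of $\A$. Being connected, it meets $\bigcup(K_1\cap K_2)$. So $M$ meets $W$. Thus no continuum in the compact set $Y\setminus W$ joins $Z_1$ to $Z_2$. By \cite[Theorem 5.2]{nad}, $Y\setminus W$ is the union of disjoint closed sets $N_1\supset Z_1\setminus W$ and $N_2\supset Z_2\setminus W$.

Take $\chi:Y\to[0,1]$ equal to $0$ on $Z_1\cup N_1$ and to $1$ on $Z_2\cup N_2$, and put
$$\gamma=(1-\chi)\gamma_1+\chi\gamma_2.$$
If $\chi(x)<1$, then $x\in\bigcup O_1$ and $|\gamma(x)-\gamma_1(x)|<\eta$. If $\chi(x)=1$, then $x\in\bigcup O_2$ and $\gamma(x)=\gamma_2(x)$. Further, each $B\in K_i$ contains a member of $\A$ on which $\gamma=\gamma_i$. It follows that $d(\gamma(B),\Theta(B))\leq\eta$ for every $B\in K$. By the choice of $\eta$, the normalization of $\gamma$ is a solution over $K$.
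\end{proof}

\subsection{Controlled lifts}

\begin{up}\label{control}
Let $\B>\mathbf 0$ and $\B'>\mathbf 0$ be levels of pseudo-arcs $X$ and $X'$, and let $k:\B\to\B'$ be a homeomorphism. Suppose $f:X\to\mathbb R$, $f':X'\to\mathbb R$ and $\varepsilon>0$ satisfy
\begin{equation}\label{match}
d\big(f(B),f'(kB)\big)<\varepsilon\quad\text{for all }B\in\B.
\end{equation}
Then $k$ has a lift $h:X\to X'$ such that $|f'h-f|\leq\varepsilon$.
\end{up}

\begin{proof}
Call a triple $(f,f',\varepsilon)$ a \textit{match} if it satisfies \eqref{match}. For every match, the compact relation
$$R(f,f',\varepsilon)=\{(x,x'):x'\in k(\B(x))\text{ and }|f(x)-f'(x')|\leq\varepsilon\}$$
projects onto both $X$ and $X'$. Given a match and $\delta>0$, we will find another match $(g,g',\eta)$ such that $R(g,g',\eta)\subset R(f,f',\varepsilon)$, and such that any two points of $X$ which $R(g,g',\eta)$ relates to the same point of $X'$ are within $\delta$ of each other.

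We may assume that every member of $\B$ has diameter greater than $\delta$. Choose $\theta>0$ so that \eqref{match} holds with $\varepsilon-3\theta$ in place of $\varepsilon$, and let $g$ and $\alpha$ be given by (P3). We apply Proposition \ref{glue} to $\B'$, with $\Theta(kB)=g(B)$ and
$$V=\{(x',s):|\alpha(s)-f'(x')|<\varepsilon-2\theta\}.$$
To check its hypothesis, fix $B\in\B$. The intervals $f'(kB)$ and $\alpha g(B)$ are at Hausdorff distance less than $\varepsilon-2\theta$. If both are non-degenerate, then the increasing affine map from the first onto the second moves points by less than $\varepsilon-2\theta$. So (P2) and (P4) give a homeomorphism $u:kB\to B$ with $|\alpha gu-f'|<\varepsilon-2\theta$. If either interval is degenerate, then every homeomorphism $u:kB\to B$ has this property. In both cases $gu$ is a solution over $\{kB\}$.

We obtain $g':X'\to\mathbb R$ with $g'(kB)=g(B)$ for all $B\in\B$, and $|\alpha g'-f'|<\varepsilon-2\theta$. Choose $\eta>0$ so that $|s-t|\leq\eta$ implies $|\alpha(s)-\alpha(t)|\leq\theta$, and so that $|g(x)-g(y)|\leq2\eta$ implies $d(x,y)<\delta$. Then $(g,g',\eta)$ is as required.

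Now repeat this step with $\delta\to0$, exchanging the roles of $X$ and $X'$ each time. The intersection of the resulting relations is compact and projects bijectively onto both factors. It is the graph of the desired homeomorphism.
\end{proof}

\begin{uc}\label{lift}
If $\A<\B$ and $\A'<\B'$, then every homeomorphism $\B\to\B'$ lifts to a homeomorphism $\A\to\A'$.
\end{uc}

\begin{proof}
Apply Proposition \ref{control} to the pseudo-arcs $\A$ and $\A'$, with $f=f'=0$.
\end{proof}

\subsection{Small lifts}
From now on all levels are levels of $P$. For a homeomorphism $j:\M\to\N$ put $\|j\|=\max_{M\in\M}d(M,jM)$. In particular $\|g\|=\max_x d(x,gx)=\|g^{-1}\|$ for $g\in\HP$. If $j$ lifts the identity of $\B$, then $M$ and $jM$ always lie in the same member of $\B$, and so
\begin{equation}\label{norm}
\|j\|\leq\max\{d(\M,\B),d(\N,\B)\}.
\end{equation}

A \textit{flag} is a finite sequence of levels $\mathbf 0=\A_0<\A_1<\dots<\A_n$. We say that $g\in\HP$ \textit{preserves} the flag if $g\A_i=\A_i$ for every $i$, where $g\A=\{g(A):A\in\A\}$.

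\begin{up}\label{small}
For each flag $\A_0<\dots<\A_n$ and each $\delta>0$, there is a number $\eta=\eta(\A_0,\dots,\A_n;\delta)>0$ with the following property. If $\M,\N>\A_n$, then every homeomorphism $j:\M\to\N$ with $\|j\|<\eta$ has a lift $g\in\HP$ which preserves the flag and satisfies $\|g\|<\delta$.
\end{up}

\begin{proof}
We use induction on $n$, with the convention that $\eta(\A_0,\dots,\A_{n-1};\delta)=\delta$ when $n=0$. Put $\eta_1=\eta(\A_0,\dots,\A_{n-1};\delta)$. Take an $\eta_1$-map $f:\A_n\to\mathbb R$, and $\varepsilon>0$ such that $|f(A)-f(A')|\leq\varepsilon$ implies $d(A,A')<\eta_1$. Choose $\eta$ so that $x\mapsto f(\A_n(x))$ varies by less than $\varepsilon$ over distances up to $\eta$.

If $\|j\|<\eta$, then Proposition \ref{control} applies with $X=X'=\A_n$, $f'=f$ and $k=j$. It gives a lift $\hat\jmath:\A_n\to\A_n$ with $\|\hat\jmath\|<\eta_1$. If $n=0$ we are done. Otherwise apply the inductive hypothesis to $\hat\jmath$.
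\end{proof}

We fix these numbers $\eta$, and keep the convention made in the proof.

\section{Proof of Theorem 1.1}

\subsection{Connectedness}
For a level $\E>\mathbf 0$ define the closed subgroup
$$G(\E)=\{h\in\HP:h(E)=E\text{ for all }E\in\E\}.$$
We will show that $G=G(\E)$ is connected. This includes the case $G(\mathbf 1)=\HP$. The topology of $G$ is given by the complete metric
$$\rho(g,h)=\max_{x\in P}\,\max\{d(gx,hx),\,d(g^{-1}x,h^{-1}x)\}.$$
Suppose for a contradiction that there is a non-constant map $c:G\to\{0,1\}$.

A \textit{frame} $\Phi$ consists of two sequences of levels
$$\mathbf 0=\A_0<\dots<\A_n<\B\leq\E\quad\text{and}\quad\mathbf 0=\A'_0<\dots<\A'_n<\B'\leq\E,$$
called its \textit{source} and \textit{target}, together with a homeomorphism $k:\B\to\B'$ which lifts the identity of $\E$. Let $T(\Phi)$ be the set of all lifts $\A_n\to\A'_n$ of $k$, and let
$$S(\Phi)=\{h\in G:h\text{ lifts }k,\text{ and }h\A_i=\A'_i\text{ for all }i\leq n\}.$$
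Each $h\in S(\Phi)$ induces an element $\bar h\in T(\Phi)$. By repeated use of Corollary \ref{lift}, $T(\Phi)$ is non-empty and $h\mapsto\bar h$ is onto.

We say that $\Phi$ is \textit{split} if $c$ is non-constant on $S(\Phi)$, and $c(h)$ depends only on $\bar h$ for $h\in S(\Phi)$. The frame $\Phi_0$ with $n=0$ and $\B=\B'=\E$ is split, because $S(\Phi_0)=G$ and $\bar h=h$.

A frame $\Psi$ \textit{refines} $\Phi$ if its two flags begin with those of $\Phi$, and its homeomorphism is a lift of $k$. In that case $S(\Psi)\subset S(\Phi)$. The members of the new source levels are unions of members of $\A_n$, so
\begin{equation}\label{dep}
\text{whether $h\in S(\Phi)$ belongs to $S(\Psi)$ depends only on $\bar h\in T(\Phi)$.}
\end{equation}

Finally, the source of $\Phi$ is \textit{$\delta$-thin} if
$$d(\A_i,\B)<\eta(\A_0,\dots,\A_{i-1};\delta)\quad\text{for some }i\leq n.$$
The same definition applies to the target. Each of these properties passes to refinements.

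\begin{ucl}\label{descent}
For every $\delta>0$, every split frame has a split refinement whose source and target are both $\delta$-thin.
\end{ucl}

\begin{proof}
It is enough to make the target $\delta$-thin. The source is then handled in the same way, by exchanging the two sides and using the map $h\mapsto c(h^{-1})$.

Let $\Phi$ be split, and let $(\cC_t)$ be an increasing path from $\A'_n$ to $\B'$ as in Proposition \ref{path}. For $g,h\in S(\Phi)$ write $g\sim_t h$ if $\cC_t(gx)=\cC_t(hx)$ for all $x\in P$. Call $t$ \textit{safe} if $c$ is constant on every class of $\sim_t$. The classes grow with $t$. Since $\Phi$ is split, $0$ is safe and $1$ is not. Let $t_*$ be the supremum of the safe numbers.
\begin{itemize}
\item If $t_*=0$, choose $t>0$ with $d(\A'_n,\cC_t)<\eta(\A'_0,\dots,\A'_{n-1};\delta)$.
\item If $t_*>0$, choose $0<s<t\leq1$ so that $s$ is safe, $t$ is not safe, and $d(\cC_s,\cC_t)<\eta(\A'_0,\dots,\A'_n;\delta)$.
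\end{itemize}
In either case $c$ is non-constant on the $\sim_t$-class $S_*$ of some $h_*\in S(\Phi)$. Put $\B_*=h_*^{-1}\cC_t$, and let $k_*:\B_*\to\cC_t$ be induced by $h_*$. Replacing $k$ with $k_*$ gives a refinement $\Phi_*$ of $\Phi$ such that $S(\Phi_*)=S_*$. If $t_*=0$, then $\Phi_*$ is split and its target is $\delta$-thin.

Now assume $t_*>0$. For $\M\in(\A_n,\B_*)$ let
$$S_\M=\{h\in S_*:h\M=\cC_s\}.$$
These sets partition $S_*$, and they are non-empty by Corollary \ref{lift}. So the two sets
$$\Lambda_i=\{\M\in(\A_n,\B_*):c(h)=i\text{ for some }h\in S_\M\},\qquad i=0,1,$$
are non-empty and cover $(\A_n,\B_*)$.

We check that $\Lambda_i$ is open. Let $h\in S_\M$ with $c(h)=i$. Choose $\delta'>0$ so that $c(hg)=i$ whenever $g\in G$ and $\|g\|<\delta'$, and put $\eta=\eta(\A_0,\dots,\A_n;\delta')$. Take $\M^+\in(\M,\B_*)$ with $d(\M,\M^+)<\eta$. Every $\N\in(\A_n,\B_*)$ sufficiently close to $\M$ satisfies $\N<\M^+$ and $d(\N,\M^+)<\eta$. For such $\N$, lift the identity of $\M^+$ to $j:\N\to\M$. Then $\|j\|<\eta$ by \eqref{norm}. By Proposition \ref{small}, $j$ has a lift $g$ which preserves $\A_0,\dots,\A_n$ and satisfies $\|g\|<\delta'$. This $g$ fixes each member of $\M^+$, hence each member of $\B_*$ and of $\E$. Therefore $hg\in S_\N$ and $c(hg)=i$, so $\N\in\Lambda_i$.

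Since $(\A_n,\B_*)$ is connected, there exists $\M\in\Lambda_0\cap\Lambda_1$. Form $\Psi$ from $\Phi_*$ by appending $\A_{n+1}=\M$ and $\A'_{n+1}=\cC_s$ to the flags. Then $c$ is non-constant on $S(\Psi)=S_\M$. Two elements of $S_\M$ which induce the same map $\M\to\cC_s$ are $\sim_s$-equivalent, and $s$ is safe. So $\Psi$ is split. Its target is $\delta$-thin by the choice of $s$ and $t$.
\end{proof}

Say that $w\in G$ is an \textit{$r$-center} for a frame $\Phi$ if every element of $T(\Phi)$ is induced by some $h\in S(\Phi)$ with $\rho(h,w)\leq r$. If $\Phi$ is split, then $c$ takes both values within distance $r$ of any $r$-center.

In the next claim it is important that $\delta$ need not be small compared with the modulus of continuity of $h$.

\begin{ucl}\label{center}
Suppose that the source and target of $\Phi$ are $\delta$-thin, and let $h\in S(\Phi)$. Then there are $v,v'\in G$ with $\|v\|,\|v'\|<\delta$ such that $v'hv$ is a $3\delta$-center for $\Phi$.
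\end{ucl}

\begin{proof}
If $n=0$, then all members of $\B$ and $\B'$ have diameter less than $\delta$. So $S(\Phi)$ has $\rho$-diameter at most $\delta$, and we can let $v$ and $v'$ be the identity.

Suppose $n\geq1$. Choose $\delta_1\in(0,\delta)$ so that $d(x,y)<\delta_1$ implies $d(hx,hy)<\delta$. Then choose $\M\in(\A_n,\B)$ with
$$d(\M,\B)<\eta(\A_0,\dots,\A_{n-1};\delta_1).$$

Let $i$ be an index witnessing that the source is $\delta$-thin. Lift the identity of $\B$ to a homeomorphism $\A_n\to\M$. If $i<n$, lift this further to self-homeomorphisms of $\A_{n-1},\dots,\A_i$ in turn. By \eqref{norm}, the last map obtained has norm at most $d(\A_i,\B)$. If $i=0$, call this map $v$. Otherwise let $v$ be its lift from Proposition \ref{small} for the flag $\A_0,\dots,\A_{i-1}$. In both cases $v$ fixes each member of $\B$, preserves $\A_0,\dots,\A_{n-1}$, and satisfies
$$v\A_n=\M\quad\text{and}\quad\|v\|<\delta.$$
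Do the same in the target with $h\M\in(\A'_n,\B')$, and take the inverse. This gives $v'$ which fixes each member of $\B'$, preserves $\A'_0,\dots,\A'_{n-1}$, and satisfies
$$v'h\M=\A'_n\quad\text{and}\quad\|v'\|<\delta.$$

Let $j\in T(\Phi)$. Then $h^{-1}(v')^{-1}jv^{-1}$ defines a self-homeomorphism of $\M$ which lifts the identity of $\B$. By \eqref{norm} and Proposition \ref{small}, it has a lift $g\in G$ which preserves $\A_0,\dots,\A_{n-1}$ and satisfies $\|g\|<\delta_1$. The homeomorphism $v'hgv$ belongs to $S(\Phi)$ and induces $j$. For every $x\in P$,
$$d(v'hgvx,\,v'hvx)\leq2\|v'\|+d(hgvx,\,hvx)<3\delta.$$
For the inverses, writing $y=h^{-1}(v')^{-1}x$, we have
$$d(v^{-1}g^{-1}y,\,v^{-1}y)\leq2\|v\|+\|g\|<3\delta.$$
Therefore $\rho(v'hgv,v'hv)\leq3\delta$.
\end{proof}

\begin{ucl}\label{conn}
The map $c$ has a point of discontinuity.
\end{ucl}

\begin{proof}
We recursively define split frames $\Phi_m$, numbers $\delta_m>0$, and $3\delta_m$-centers $w_m$ for $\Phi_m$. Begin with $\Phi_0$, $\delta_0=\diam P$, and $w_0$ equal to the identity.

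Given $\Phi_m$, $\delta_m$ and $w_m$, choose $\delta_{m+1}\in(0,\delta_m/2)$ so that $w_m$ and $w_m^{-1}$ both vary by less than $\delta_m$ over distances up to $\delta_{m+1}$. By Claim \ref{descent}, $\Phi_m$ has a split refinement $\Phi_{m+1}$ whose source and target are $\delta_{m+1}$-thin. The set $S(\Phi_{m+1})$ is non-empty and $w_m$ is a $3\delta_m$-center for $\Phi_m$. So by \eqref{dep} there exists $h\in S(\Phi_{m+1})$ with $\rho(h,w_m)\leq3\delta_m$. Let $w_{m+1}=v'hv$ be the $3\delta_{m+1}$-center given by Claim \ref{center}.

For every $x\in P$ we have
$$d(w_{m+1}x,w_mx)\leq\|v'\|+d(hvx,w_mvx)+d(w_mvx,w_mx)\leq5\delta_m.$$
The same estimate applies to $w_{m+1}^{-1}=v^{-1}h^{-1}(v')^{-1}$ and $w_m^{-1}$. Hence $\rho(w_{m+1},w_m)\leq5\delta_m$, and $(w_m)$ converges to some $w\in G$. Since $c$ takes both values within distance $3\delta_m$ of $w_m$, it is not continuous at $w$.
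\end{proof}

This contradiction shows that $G(\E)$ is connected. In particular $\HP$ is connected. It is non-trivial, since by Corollary \ref{lift} it acts transitively on $(\mathbf 0,\mathbf 1)$. Therefore $\dim\HP\geq1$.

\subsection{Dimension}
We now construct a compactification of $\HP$ to which Proposition \ref{levpol} applies. Claim \ref{lemb} below can be viewed as a quantitative form of Lewis's theorem \cite{lew83}.

Let $I$ be the set of rationals in $(0,\frac12\diam P)$. By (P1), for every $x\in P$ and $r\in I$ there is a point $x'$ such that
\begin{equation}\label{partner}
d(x,x')=r,\text{ and $x,x'$ lie in a continuum of diameter at most }2r.
\end{equation}
Starting from a countable dense set and repeatedly adding such points, we get a countable dense set $Q=\{q_1,q_2,\dots\}\subset P$ which contains a point $x'$ as in \eqref{partner} for each $x\in Q$ and $r\in I$.

Give $P\times P$ the maximum metric, and let $2^{P\times P}$ be the space of its non-empty closed subsets. Homeomorphisms converge uniformly to a homeomorphism exactly when their graphs converge to its graph. So
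$$h\mapsto(\operatorname{graph}h,\ h\restriction Q)$$
embeds $\HP$ in $2^{P\times P}\times P^Q$. Identify $\HP$ with its image, and let $K$ be its closure. On $K$ we use the metric
$$\max\Big\{d(R_1,R_2),\ \sum_{i=1}^\infty2^{-i}d\big(e_1(q_i),e_2(q_i)\big)\Big\}$$
between $(R_1,e_1)$ and $(R_2,e_2)$. Note that $(x,e(x))\in R$ whenever $(R,e)\in K$ and $x\in Q$.

Fix $\varepsilon>0$. For $r\in I$ let $U_r$ be the set of $(R,e)\in K$ such that all pairs $(x,y),(x',y')\in R$ satisfy:
\begin{enumerate}
\item[(i)] if $d(x,x')\leq2r$, then $d(y,y')<\varepsilon$; and
\item[(ii)] if $d(x,x')\geq r$, then $y\neq y'$.
\end{enumerate}
These conditions say that $R\times R$ misses a certain compact set, so $U_r$ is open. By uniform continuity, the open set $U=\bigcup_{r\in I}U_r$ contains $\HP$.

\begin{ucl}\label{lemb}
Every continuum $Y\subset U$ has diameter at most $2\varepsilon$.
\end{ucl}

\begin{proof}
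Cover $Y$ by finitely many sets $U_r$, each of which meets $Y$, and let $r$ be the largest index used. For this $r$, condition (ii) holds at every point of $Y$, and (i) holds at some point $(R_*,e_*)\in Y$.

Let $x\in Q$. Take $x'\in Q$ and a continuum $A\supset\{x,x'\}$ as in \eqref{partner}. Consider the continua
$$L=\{e(x):(R,e)\in Y\}\quad\text{and}\quad L'=\{e(x'):(R,e)\in Y\}.$$
Suppose they meet. Then one contains the other. By \eqref{coin}, for every map $f:P\to\mathbb R$ there exists $(R,e)\in Y$ with $f(e(x))=f(e(x'))$. Since $P$ is chainable and $Y$ is compact, there exists $(R,e)\in Y$ with $e(x)=e(x')$. This contradicts (ii). So $L\cap L'=\varnothing$.

Choose homeomorphisms $h_m\to(R_*,e_*)$ such that $h_m(A)$ converges to a continuum $M$. Each point of $M$ is $R_*$-related to a point of $A$, so $\diam M<\varepsilon$ by (i). Also $M$ contains both $e_*(x)\in L$ and $e_*(x')\notin L$. By hereditary indecomposability $L\subset M$. We have shown that
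$$d(e_1(x),e_2(x))<\varepsilon\quad\text{for all }x\in Q\text{ and }(R_1,e_1),(R_2,e_2)\in Y.$$

It remains to compare $R_1$ and $R_2$. Let $(x,y)\in R_1$. Choose $x_m\in Q$ converging to $x$, such that $e_1(x_m)$ and $e_2(x_m)$ converge to points $y_1$ and $y_2$. Then $(x,y_1)\in R_1$, $(x,y_2)\in R_2$, and $d(y_1,y_2)\leq\varepsilon$. Since $R_1$ satisfies (i) for some index, $d(y,y_1)<\varepsilon$. Thus $(x,y)$ is within $2\varepsilon$ of $R_2$. By symmetry $d(R_1,R_2)\leq2\varepsilon$.
\end{proof}

Claim \ref{lemb} and Proposition \ref{levpol} give $\dim\HP\leq1$. This completes the proof of Theorem \ref{main}.

\section{Powers and small subgroups}

A product of $n$ non-degenerate continua has dimension at least $n$. The group $\HP$ is connected and completely metrizable, and yet its powers behave like those of Erd\H{o}s space.

\begin{ut}
For $1\leq n\leq\omega$, the group $\HP^n$ is connected and $1$-dimensional. Every neighborhood of the identity in $\HP$ contains a non-trivial closed connected subgroup.
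\end{ut}

\begin{proof}
Products of connected spaces are connected. For the dimension it suffices to consider $\HP^\omega\subset K^\omega$. With $U$ as in Claim \ref{lemb}, the set $U^m\times K\times K\times\cdots$ is an open neighborhood of $\HP^\omega$. The first $m$ projections of any continuum in this set have diameter at most $2\varepsilon$. Since $m$ and $\varepsilon$ are arbitrary, Proposition \ref{levpol} applies.

For each level $\E>\mathbf 0$, the closed subgroup $G(\E)$ is connected by Section 4.1. It is non-trivial because it acts transitively on $(\mathbf 0,\E)$, by Corollary \ref{lift}. Finally, its elements satisfy $\|g\|\leq d(\mathbf 0,\E)$, and this can be made arbitrarily small by Proposition \ref{path}.
\end{proof}

The argument of \cite{dims} shows that $\mathfrak E$ becomes connected when a point at infinity is adjoined, and \cite{lip} shows the same for its copy in the Julia set of $e^z-1$. In $\HP$ no point has to be added, and connected sets occur at every scale, although by \cite{lew83} none of the non-degenerate ones is compact.

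\begin{thebibliography}{HD}

\bibitem{bing} R. H. Bing, Concerning hereditarily indecomposable continua, Pacific J. Math. 1 (1951), 43--51.

\bibitem{bj} R. H. Bing, F. B. Jones, Another homogeneous plane continuum, Trans. Amer. Math. Soc. 90 (1959), 171--192.

\bibitem{bre} B. L. Brechner, On the dimensions of certain spaces of homeomorphisms, Trans. Amer. Math. Soc. 121 (1966), 516--548.

\bibitem{erd} J. J. Dijkstra, J. van Mill, Erd\H{o}s space and homeomorphism groups of manifolds, Mem. Amer. Math. Soc. 208 (2010), no. 979.

\bibitem{dims} P. Erd\H{o}s, The dimension of the rational points in Hilbert space, Ann. of Math. (2) 41 (1940), 734--736.

\bibitem{is} T. Irwin, S. Solecki, Projective Fra\"iss\'e limits and the pseudo-arc, Trans. Amer. Math. Soc. 358 (2006), 3077--3096.

\bibitem{kot} K. Kawamura, L. G. Oversteegen, E. D. Tymchatyn, On homogeneous totally disconnected $1$-dimensional spaces, Fund. Math. 150 (1996), 97--112.

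\bibitem{kel} J. L. Kelley, Hyperspaces of a continuum, Trans. Amer. Math. Soc. 52 (1942), 22--36.

\bibitem{lp} M. Levin, R. Pol, A metric condition which implies dimension $\leq1$, Proc. Amer. Math. Soc. 125 (1997), 269--273.

\bibitem{lew83} W. Lewis, Pseudo-arcs and connectedness in homeomorphism groups, Proc. Amer. Math. Soc. 87 (1983), 745--748.

\bibitem{lewp} W. Lewis, Continuum theory problems, Topology Proc. 8 (1983), 361--394.

\bibitem{lew84} W. Lewis, The pseudo-arc of pseudo-arcs is unique, Houston J. Math. 10 (1984), 227--234.

\bibitem{lew85} W. Lewis, Continuous curves of pseudo-arcs, Houston J. Math. 11 (1985), 91--99.

\bibitem{lews} W. Lewis, The pseudo-arc, Bol. Soc. Mat. Mexicana (3) 5 (1999), 25--77.

\bibitem{lip} D. S. Lipham, Erd\H{o}s space in Julia sets, arXiv:2004.12976.

\bibitem{moi} E. E. Moise, An indecomposable plane continuum which is homeomorphic to each of its nondegenerate subcontinua, Trans. Amer. Math. Soc. 63 (1948), 581--594.

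\bibitem{nad} S. B. Nadler, Jr., Continuum Theory: An Introduction, Marcel Dekker, New York, 1992.

\bibitem{ot} L. G. Oversteegen, E. D. Tymchatyn, On the dimension of certain totally disconnected spaces, Proc. Amer. Math. Soc. 122 (1994), 885--891.

\end{thebibliography}
\end{document}
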